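# Error estimates of order one half for the thresholding scheme for the curvature flow of networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the error of the multiphase thresholding scheme of Merriman, Bence and Osher for planar networks with triple junctions. As long as the exact flow is smooth, the error is $O(\sqrt h)$, where $h$ is the time step, both for the phases in $L^\infty(0,T;L^1)$ and for the energy. Nothing is assumed about the numerical solution, and the surface tensions may be unequal. The proof inserts a consistency analysis into the continuous relative energy inequality and improves the outcome by duality. For the energy, the order is optimal.

## 1. Introduction

Networks of curves that move by curvature and meet at triple junctions are a standard model of grain growth. The thresholding scheme of Merriman, Bence and Osher [15] computes this motion by alternating a convolution with the heat kernel and a pointwise selection of a phase. Esedoğlu and Otto [3] extended it to unequal surface tensions and found its variational structure.

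For two phases, the comparison principle is available. Convergence was proved by Evans [4] and by Barles and Georgelin [1], and rates were obtained by Ishii [9] and by Swartz and Yip [19].

With three or more phases there is no comparison principle. The formal analysis and computations of Ruuth [16] indicate that junctions reduce the accuracy to $O(\sqrt h)$. Laux and Otto [11, 12] and Laux and Lelmi [10] proved convergence to weak solutions, assuming that the approximate energies converge to the energy of the limit. Under this assumption, the weak–strong uniqueness theorem of Fischer, Hensel, Laux and Simon [6] identifies the limit with the classical solution. These results give no rate. For vectorial Allen–Cahn approximations, see the rates of Fischer and Marveggio [8] for a class of potentials, and the recent convergence result of Laux and Takasao [13].

This paper makes two contributions:

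- It proves the predicted order $\sqrt h$ in the presence of junctions, uniformly in time and without any assumption on the numerical solution.
- It proves the same order for the energy, where it is optimal.

The strategy comes from the work of Feireisl, Lukáčová-Medviďová and She [5] on the compressible Navier–Stokes system. One proves energy stability and a consistency formulation with smooth test functions, and inserts both into the *continuous* relative energy inequality. Our relative energy is the one of [6], built on the paired calibrations of Lawlor and Morgan [14]. As in [7], we evaluate it on nonlinear functions of a diffuse profile.

Two further arguments are needed. First, the discrete relative energy can be negative at a junction. We bound it below by $-C\sqrt h$ by comparing several length scales. Second, a relative energy of size $\sqrt h$ gives only an $L^1$ error of size $h^{1/4}$. We recover the full order by a duality argument of Aubin–Nitsche type.

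The rest of this section describes the continuous problem. Section 2 introduces the scheme and proves its stability and consistency. Section 3 states and proves the error estimates. Auxiliary results are proved in the Appendix.

### 1.1. Classical solutions

Let $\mathbb T$ be a flat two-dimensional torus and $P\ge2$. As in [6], the surface tensions are
$$\sigma_{ij}=|Q_i-Q_j|,\qquad Q_1,\dots,Q_P\ \text{ affinely independent points}.$$
This includes equal tensions. The strict triangle inequality holds. By Schoenberg's theorem [17], $\langle a,b\rangle=-a\cdot\sigma b$ is a scalar product on $\{a\in\mathbb R^P:\sum a_i=0\}$, and we denote its norm by $|\cdot|_\sigma$. A *partition* is a measurable map $\chi$ from $\mathbb T$ to the unit vectors $e_1,\dots,e_P$.

**Definition 1.1.** A *classical solution* on $[0,T]$ is a family of disjoint open phases $\Omega_i(t)$ whose complement $\Gamma(t)$ is a finite union of edges with the following properties.

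- Each edge is a $C^\infty$ family, for $t\in[0,T]$, of embeddings of $[0,1]$ or of the circle. It separates two different phases.
- Edges meet only at end points. Each end point is a junction of exactly three edges and three different phases.
- Let $\Gamma_{ij}$ be the union of the edges between $\Omega_i$ and $\Omega_j$. Let $n_{ij}$ be its normal pointing into $\Omega_j$, let $\tau_{ij}=n_{ij}^\perp$, and let $V_{ij}$ be its velocity in the direction $n_{ij}$. Then
$$V_{ij}=-\tau_{ij}\cdot\partial_\tau n_{ij}\ \text{ on }\Gamma_{ij},\qquad {\sum}^\circ\sigma_{ij}n_{ij}=0\ \text{ at junctions}.$$

Here $\partial_\tau$ is the derivative along $\tau_{ij}$. At a junction we label the phases $1,2,3$, and $\sum^\circ$ runs over $ij=12,23,31$. The three angles lie in $(0,\pi)$, and the three tangents are all outgoing or all incoming. Also $\sum^\circ\sigma_{ij}V_{ij}=0$, since the $V_{ij}$ are the normal components of the junction velocity. For short-time existence see [2].

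We write $\bar\chi(t)$ for the corresponding partition and set
$$E(\bar\chi)=\sum_{i<j}\sigma_{ij}|\Gamma_{ij}|,\qquad E_0=E(\bar\chi(0)),\qquad d_{ij}=\min\{\operatorname{dist}(\cdot,\Gamma_{ij}),1\}.$$
For a family $(g_i)$ of scalars or vectors, $g_{ij}=(g_i-g_j)/\sigma_{ij}$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb T)$, $D(x,r)$ for a disc, and $(\nabla B)_{ab}=\partial_bB_a$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\sigma$, $\mathbb T$ and the classical solution.

### 1.2. Calibrations

The following version of the construction in [6] has the regularity we need. It is proved in Appendix A.

**Proposition 1.2.** *There are vector fields $B\in C^6$ and $\xi_i\in W^{2,\infty}$ and Lipschitz functions $\vartheta_i$ on $[0,T]\times\mathbb T$ such that, with $D_t=\partial_t+B\cdot\nabla$:*

*(a) $B\cdot n_{ij}=V_{ij}$ and $\xi_{ij}=n_{ij}$ on $\Gamma_{ij}$;*

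*(b) $|\xi_{ij}|\le1-c\,d_{ij}^2$ and $\big|D_t|\xi_{ij}|^2\big|\lesssim d_{ij}^2$;*

*(c) $D_t\vartheta_i=0$, $\vartheta_i\approx\min\{\operatorname{dist}(\cdot,\Omega_i),1\}$ and $\vartheta_i+\vartheta_j\approx d_{ij}$.*

Since $|\xi_{ij}|$ is maximal on $\Gamma_{ij}$, all derivatives of $\xi_{ij}$ are tangential there, and $\operatorname{div}\xi_{ij}=-V_{ij}$. For $|p|\le1$,
$$|p-\xi_{ij}|^2+d_{ij}^2+(1-|\xi_{ij}|^2)\lesssim1-\xi_{ij}\cdot p.\tag{1.1}$$

Suppose a vector field $H$ is normal to $\Gamma_{ij}$ and satisfies $|H|+\lambda|\nabla H|\le A$, where $0<\lambda\lesssim1$. Comparison with the nearest point of $\Gamma_{ij}$ gives $H=\beta\xi_{ij}+O(A\min\{d_{ij}/\lambda,1\})$ with $|\beta|\le A$. Hence
$$|H\cdot(p-\xi_{ij})|\lesssim A\big(1-\xi_{ij}\cdot p+\min\{d_{ij}^2/\lambda^2,1\}\big).\tag{1.2}$$

### 1.3. Relative energy

The relative energy of a partition is $E(\chi)-\int\chi\cdot g$, where $g_i=\operatorname{div}\xi_i-\vartheta_i$. It vanishes at $\bar\chi$. Put
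$$\eta_i=\partial_t\xi_i+\vartheta_iB+\big[(B\cdot\nabla)\xi_i+\xi_i\operatorname{div}B-(\nabla B)\xi_i-B\operatorname{div}\xi_i\big].$$
This field is Lipschitz. The bracket is the divergence of an antisymmetric matrix, so
$$\partial_tg_i=\operatorname{div}\eta_i-\vartheta_i\operatorname{div}B.\tag{1.3}$$
We use the continuous relative energy inequality of [6] in the following pointwise form.

**Lemma 1.3.** *For $|p|\le1$,*
$$L_{ij}(p):=\operatorname{div}B-p\cdot(\nabla B)p+\tfrac12(B\cdot p)^2+\tfrac12g_{ij}^2-\eta_{ij}\cdot p\lesssim1-\xi_{ij}\cdot p.$$

*Proof.* With $\xi=\xi_{ij}$,
$$\begin{aligned}L_{ij}(p)={}&(1-\xi\cdot p)\operatorname{div}B-(p-\xi)\cdot\nabla B(p-\xi)-(D_t\xi+\nabla B^T\xi)\cdot(p-\xi)\\&-\xi\cdot D_t\xi+\tfrac12(B\cdot p+g_{ij})^2.\end{aligned}$$
On $\Gamma_{ij}$ we have $B\cdot\xi+g_{ij}=0$. Moreover $D_t\xi+\nabla B^T\xi$ is normal there, because $B$ transports $\Gamma_{ij}$. Now apply Proposition 1.2(b), (1.1) and (1.2) with $\lambda=1$. ∎

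## 2. Numerical method

### 2.1. Thresholding scheme

Let $t_n=nh$ and $s=\sqrt h$. Let $\gamma_r$ be the Gaussian density on $\mathbb R^2$ with covariance $r^2\,\mathrm{Id}$. Then $G=\gamma_s*\gamma_s$ is the heat kernel at time $h$.

**Definition 2.1** ([15, 3]). Set $\chi^0=\bar\chi(0)$. Given $\chi^n$, set $\chi^{n+1}(x)=e_k$, where $k$ is the smallest index minimizing $\sum_j\sigma_{kj}(G*\chi_j^n)(x)$.

The approximate energy at scale $r$ is
$$E_r(\chi)=\frac{c_0}r\int u\cdot\sigma u,\qquad u=\gamma_r*\chi,\qquad c_0=\frac{\sqrt\pi}2.$$

### 2.2. Preliminary estimates

We first recall some facts from [3]. Put $\sigma_\chi(x,y)=\chi(x)\cdot\sigma\chi(y)$ and $m(z)=\int\sigma_\chi(x,x+z)\,dx$. Then $E_r=\frac{c_0}r\int\gamma_{\sqrt2r}\,m$, and $m$ is even and subadditive. Consequently
$$\Delta_r:=E_r-E_{2r}\ge0,\qquad m(z)\lesssim(r+|z|)E_r.$$
Slicing along lines parallel to $z$ shows that $E_r(\bar\chi)\le E(\bar\chi)$.

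From now on we consider partitions with $E_s\le E_0$ and scales $r=2^ks$, $k\ge0$. With $q(u)=\sum_{a<b}u_au_b$, the bound on $m$ gives
$$\int r^{-2}e^{-|z|/r}m(z)\,dz+\|u-\chi\|_1+r\|\nabla u\|_1+\|q(u)\|_1\lesssim r.\tag{2.1}$$

**Profile functions.** Let $\mathcal N$ be the standard normal distribution function and $I=\mathcal N'\circ\mathcal N^{-1}$. For $0<v\le\frac12$, the usual tail bounds give
$$v\lesssim I(v)\lesssim v^{3/4},\qquad v|I'(v)|\le I(v),\qquad|I'(v)|\lesssim v^{-1/4}.$$
In particular $I^2$ is Lipschitz. If $0\le f\le1$, then
$$r|\nabla\gamma_r*f|\le I(\gamma_r*f),\tag{2.2}$$
because half-planes maximize the Gaussian first moment at given mass. Define $\psi_1,\psi_2$ by $\psi_m(0)=0$ and
$$\psi_1'(v)=\sqrt\pi\,\frac{v(1-v)}{I(v)},\qquad\psi_2'(v)=2\sqrt\pi\,I(v).$$
Then $\psi_m(1-v)=1-\psi_m(v)$, and $\psi_m'$ and $I\psi_m''$ are bounded.

**The dominant pair.** At a point $x$, let $i<j$ index the two largest components of $\gamma_{2r}*\chi$, with a fixed rule for ties. Let $\omega(x)$ be the sum of the other components. With $v=u_i$, set
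$$p=-\frac{r\nabla u_i}{I(v)},\qquad w_1=\frac{\sqrt\pi}r\,v(1-v),\qquad w_2=\frac{2\sqrt\pi}r\,I(v)^2,$$
and set $p=0$ if $v\in\{0,1\}$. Then $|p|\le1$ by (2.2), $w_2\lesssim w_1$, and $\int w_1\lesssim1$. Whenever $p$ or $w_m$ occurs in a formula, $i,j$ denote this pair. For a fixed time $t$, put
$$A_r=E_r-\sum_k\int\chi_k\operatorname{div}\xi_k,\qquad X_r=\int\sigma_{ij}w_1(1-\xi_{ij}\cdot p),$$
$$Z_r=\frac1r\int\omega,\qquad Y_r=X_r+Z_r+\Delta_r.$$

**Lemma 2.2.** *For $m=1,2$ and $k\notin\{i,j\}$,*
$$u=ve_i+(1-v)e_j+O(\omega),\qquad r\nabla u=-I(v)(e_i-e_j)\otimes p+O(\omega),$$
$$\nabla\psi_m(u_i)=-w_mp,\qquad\nabla\psi_m(u_j)=w_mp+O(\omega/r),\qquad\nabla\psi_m(u_k)=O(\omega/r).$$
*Consequently, for Lipschitz vector fields $H_k$ and Lipschitz functions $a$,*
$$\sum_k\int\psi_m(u_k)\operatorname{div}H_k=\int\sigma_{ij}w_mH_{ij}\cdot p+O(\|H\|_\infty Z_r),\tag{2.3}$$
$$|A_r-X_r|\lesssim Z_r+r,\qquad\Big|\int\sigma_{ij}(w_1-w_2)a\Big|\lesssim\|a\|_{W^{1,\infty}}(Y_r+r).\tag{2.4}$$

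The next function will convert changes of $u$ into normal velocities. Gradients in $u$ are taken with respect to $\langle\cdot,\cdot\rangle$.

**Lemma 2.3.** *On the probability simplex in $\mathbb R^P$ there is a $C^{1,3/4}$ function $\Psi(g,u)=\sum_kg_k\Psi_k(u)$ with the following properties for $|g|\lesssim1$.*

*(a) $\sum\Psi_k=1$ and $0\le\Psi_k\lesssim u_k$. On the edges of the simplex, $\Psi_k(u)=\psi_2(u_k)$. Moreover $|\nabla\Psi|\lesssim q(u)^{3/4}$.*

*(b) For $i\ne j$, we have $\nabla\Psi(g,u)=\frac12g_{ij}\psi_2'(u_i)(e_i-e_j)+R$, where*
$$|R|\big(|R|+\psi_2'(u_i)\big)\lesssim1-u_i-u_j.$$

*(c) If $|u'-u|\lesssim\rho+s\,q(u)^{3/4}$ for some $\rho\ge0$, then*
$$|\Psi(g,u')-\Psi(g,u)-\langle\nabla\Psi(g,u),u'-u\rangle|\lesssim s^2q(u)+\rho^{7/4}.$$

Both lemmas are proved in Appendix A. The coercivity of the discrete relative energy is proved in Appendix B. To state it, write
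$$U_k=\psi_1(u_k),\qquad\mu_k=\sqrt\pi\,u_k(1-u_k)/r,$$
so that $|\nabla U_k|\le\mu_k$.

**Proposition 2.4.** *There are $\varepsilon_0,r_0>0$ such that the following holds at scale $r=s$, for every $t\in[0,T]$ and every partition with $E_s(\chi)\le E_0$.*

*(a) $A_s\ge-Cs$ and $Y_s\lesssim A_s^++s$.*

*(b) For Lipschitz $\Theta$ with $0\le\Theta\le1$, we have $\int\Theta\mu_k\lesssim\int U_k(|\nabla\Theta|+\Theta)+Y_s$.*

*(c) For $2s\le R\le r_0$, the set $\{\chi\cdot(\gamma_R*\chi)<\varepsilon_0\}$ has area $O(RY_s)$.*

### 2.3. Energy stability

In a given time step we write $\chi=\chi^n$, $\chi'=\chi^{n+1}$, $u=\gamma_s*\chi$, $u'=\gamma_s*\chi'$ and $\delta u=u'-u$. Put
$$b(\tilde\chi,\chi)=\frac{c_0}s\int\tilde\chi\cdot\sigma\,G*\chi,\qquad\mathcal D^n=\frac{c_0}s\int|\delta u|_\sigma^2.$$
By construction, $\chi'$ minimizes $b(\cdot,\chi)$ among partitions. Expanding $E_s(\chi')=b(\chi',\chi')$ gives the inequality of [3]: for every partition $\tilde\chi$,
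$$E_s(\chi')-E_s(\chi)+\mathcal D^n=2b(\chi'-\chi,\chi)\le2b(\tilde\chi-\chi,\chi).\tag{2.5}$$
The choice $\tilde\chi=\chi$ yields
$$E_s(\chi^{n+1})\le E_s(\chi^n)\le E_0,\qquad\sum_n\mathcal D^n\le E_0.\tag{2.6}$$

### 2.4. Consistency formulation

As in [11], the inner variation of $E_s$ along a vector field $\zeta$ is
$$\delta E(\chi;\zeta)=\frac{2c_0}s\int\chi\cdot\sigma\operatorname{div}(\zeta\,G*\chi).$$

**Lemma 2.5 (Consistency).** *Let $\zeta\in C^3$ and $B=B(t_n)$. With $p$, $w_m$ and $Z_s$ formed from $\chi$,*
$$\delta E(\chi;\zeta)=\int\sigma_{ij}\big(w_1\operatorname{div}\zeta-w_2\,p\cdot(\nabla\zeta)p\big)+O\big(\|\nabla\zeta\|_\infty Z_s+h\|\nabla^3\zeta\|_\infty\big),\tag{2.7}$$
$$E_s(\chi')-E_s(\chi)+\mathcal D^n\le h\,\delta E(\chi;B)+\frac h2\int\sigma_{ij}w_2(B\cdot p)^2+Ch(Z_s+s),\tag{2.8}$$
$$h\,\delta E(\chi';\zeta)=\sqrt\pi\,s\int\langle\zeta\cdot\nabla u',\delta u\rangle+O\big(s^{3/2}\|\nabla\zeta\|_\infty\|\delta u\|_2\big).\tag{2.9}$$

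*Proof.* Write $z=y-x$ and $\bar x=(x+y)/2$, and abbreviate $[F]=\iint\sigma_\chi(x,y)G(z)F\,dx\,dy$. We have
$$\gamma_s(x'-x)\gamma_s(x'-y)=G(z)\gamma_{s/\sqrt2}(x'-\bar x).$$
Let $a$ be a scalar field and $A$ a symmetric matrix field. Expand them about $\bar x$. The linear terms integrate to zero in $x'$, so (2.1) gives
$$\int a\,u\cdot\sigma u=[a(\bar x)]+O(s^3\|\nabla^2a\|_\infty),$$
$$-2s^2\int\sum_{k,l}A_{kl}\langle\partial_ku,\partial_lu\rangle=\Big[\operatorname{tr}A(\bar x)-\frac{z\cdot A(\bar x)z}{2s^2}\Big]+O(s^3\|\nabla^2A\|_\infty).\tag{2.10}$$
By Lemma 2.2,
$$\frac{c_0}s\,u\cdot\sigma u=\sigma_{ij}w_1+O(\omega/s),\qquad2c_0s\langle\partial_ku,\partial_lu\rangle=\sigma_{ij}w_2p_kp_l+O(\omega/s).$$
Symmetrizing in $x$ and $y$, we find
$$\delta E(\chi;\zeta)=\frac{c_0}s\Big[\operatorname{div}\zeta(x)+\operatorname{div}\zeta(y)-\frac{z\cdot(\zeta(y)-\zeta(x))}{2s^2}\Big].$$
Expansion about $\bar x$ and the preceding identities give (2.7).

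For (2.8), take $\tilde\chi=\chi\circ(\mathrm{id}+hB)^{-1}$ in (2.5). A change of variables replaces $G(z)$ by $G(z+hB(y))\det(\mathrm{Id}+h\nabla B(y))$. This kernel equals
$$G+h\big(G\operatorname{div}B(y)+B(y)\cdot\nabla G\big)+\tfrac{h^2}2(B\otimes B)(\bar x):\nabla^2G+O\big(hs\cdot s^{-2}e^{-|z|/s}\big).$$
The first-order term contributes $h\,\delta E(\chi;B)$. For the second-order term use (2.10) with $A=B\otimes B$. The remainder is bounded by (2.1).

Finally, differentiate the minimality of $\chi'$ along $\chi'\circ(\mathrm{id}+\varepsilon\zeta)^{-1}$. This gives $\int\chi'\cdot\sigma\operatorname{div}(\zeta\,G*\chi)=0$, and hence
$$\delta E(\chi';\zeta)=\frac{2c_0}s\int\chi'\cdot\sigma\operatorname{div}(\zeta\,\gamma_s*\delta u)=\frac{2c_0}s\int\sigma\delta u\cdot(-\zeta\cdot\nabla u'+\mathcal C),$$
where
$$\mathcal C(x)=\int\big(\gamma_s(x-y)\operatorname{div}\zeta(y)-(\zeta(y)-\zeta(x))\cdot\nabla\gamma_s(x-y)\big)\big(\chi'(y)-\chi'(x)\big)\,dy.$$
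We could subtract $\chi'(x)$ because the kernel has zero integral in $y$. By (2.1), $\|\mathcal C\|_2\lesssim\sqrt s\,\|\nabla\zeta\|_\infty$. This proves (2.9). ∎

## 3. Error estimates

**Theorem 3.1 (Convergence rates).** *Let $\bar\chi$ be a classical solution on $[0,T]$, and let $\chi^n$ be given by Definition 2.1. There are $C,h_0>0$, depending only on $\sigma$, $\mathbb T$ and $\bar\chi$, such that for $h\le h_0$*
$$\max_{t_n\le T}\Big(\|\chi^n-\bar\chi(t_n)\|_{L^1(\mathbb T)}+\big|E_{\sqrt h}(\chi^n)-E(\bar\chi(t_n))\big|\Big)\le C\sqrt h.$$

**Remark 3.2.** The order is optimal for the energy. If $\bar\chi$ has a junction, (B.1) and (B.2) below give $\Delta_r(\bar\chi)\gtrsim r$ for all small $r$. Hence
$$E_s(\bar\chi)=E_{s/2}(\bar\chi)-\Delta_{s/2}(\bar\chi)\le E(\bar\chi)-cs.$$
For a stationary network, such as the honeycomb, (2.6) then shows that the energy error is at least $c\sqrt h$ at every step. The $L^1$ order is the one predicted in [16]. We do not prove a matching lower bound in $L^1$.

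**Remark 3.3.** The theorem verifies the energy convergence hypothesis of [11] on $[0,T]$, with a rate.

The proof uses the solution of a backward heat equation on the network, constructed in Appendix C. We write $\partial_t^\circ$ for the time derivative along normal trajectories, and use the convention $f_{ji}=-f_{ij}$.

**Lemma 3.4 (Dual fields).** *Let $t_N\le T$ and $0<\ell\le1$, and put $\lambda(t)=(\ell^2+t_N-t)^{1/2}$. Let $f^N$ be given on $\Gamma(t_N)$, with $|\partial_\tau^kf^N|\le C_k\ell^{-k}$ for all $k$. Assume it vanishes within arclength $2\ell$ of the junctions. Then there are a vector field $\zeta$ and a function $\theta$ on $[0,t_N]\times\mathbb T$ such that $f_{ij}=\zeta\cdot n_{ij}$ satisfies*
$$f(t_N)=f^N,\qquad\partial_t^\circ f+\partial_\tau^2f=0,\qquad\theta=-\partial_\tau f\quad\text{on }\Gamma.$$
*Moreover,*
$$|\partial_t^a\nabla^k\zeta|\lesssim\lambda^{-k-2a}\ \ (k+2a\le4),\qquad|\nabla^k\theta|\lesssim\lambda^{-1-k}\ \ (k\le2),\qquad\|\operatorname{div}\zeta(t)\|_{W^{1,\infty}}\lesssim1.$$

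**Proof of Theorem 3.1.** We write $A^n,Y^n$ for $A_s,Y_s$ formed from $\chi^n$ at time $t_n$, and $g^n=g(t_n)$.

### Step 1. The relative energy is $O(s)$

Set $F^n=E_s(\chi^n)-\int\Psi(g^n,u^n)$. By (2.1), $F^n=A^n+\int\chi^n\cdot\vartheta(t_n)+O(s)$. Since $A^0\le0$, we have $F^0\le Cs$. By Proposition 2.4(a), for a fixed large $C_0$,
$$Y^n+\int\chi^n\cdot\vartheta(t_n)\lesssim F^n+C_0s.\tag{3.1}$$
Write $F^{n+1}-F^n=R_1+R_2+R_3$, where
$$R_1=E_s(\chi')-E_s(\chi)+\mathcal D^n,\qquad R_3=-\int\Psi(g^{n+1}-g^n,u),$$
$$R_2=-\mathcal D^n-\int\big(\Psi(g^{n+1},u')-\Psi(g^{n+1},u)\big).$$
Below, continuous fields are evaluated at $t_n$.

**Term $R_1$.** By (2.8), (2.7) and (2.4),
$$R_1\le h\int\sigma_{ij}w_2\big(\operatorname{div}B-p\cdot(\nabla B)p+\tfrac12(B\cdot p)^2\big)+Ch(Y^n+s).$$

**Term $R_2$.** Define the residual
$$\rho^n=\delta u+\frac s{\sqrt\pi}\nabla\Psi(g^{n+1},u),\qquad\mathcal R^n=\frac{c_0}s\int|\rho^n|_\sigma^2.$$
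Completing the square and using Lemma 2.3(c), we obtain
$$R_2\le-\mathcal R^n+\frac s{2\sqrt\pi}\int|\nabla\Psi(g^{n+1},u)|_\sigma^2+C\int\big(s^2q(u)+|\rho^n|^{7/4}\big).$$
By Young's inequality, $|\rho|^{7/4}\le\varepsilon|\rho|^2/s+C_\varepsilon s^7$. Also $|e_i-e_j|_\sigma^2=2\sigma_{ij}$ and $\psi_2'(v)^2=2\sqrt\pi\,sw_2$. Lemma 2.3(b) therefore gives
$$R_2\le-\tfrac12\mathcal R^n+\frac h2\int\sigma_{ij}w_2g_{ij}^2+Ch(Y^n+s).$$

**Term $R_3$.** The functions $\Psi_k(u)$, $\psi_2(u_k)$ and $\chi_k$ differ by $O(s)$ in $L^1$. Integrate (1.3) over the time step and use (2.3). This gives
$$R_3\le-h\int\sigma_{ij}w_2\,\eta_{ij}\cdot p+Ch\Big(Y^n+\int\chi\cdot\vartheta+s\Big).$$

The three main terms add up to $h\int\sigma_{ij}w_2L_{ij}(p)$. By Lemma 1.3 and (3.1),
$$F^{n+1}-F^n+\tfrac12\mathcal R^n\le Ch(F^n+C_0s).$$
Gronwall's lemma yields
$$|A^n|+Y^n+\int\chi^n\cdot\vartheta(t_n)+\sum_k\mathcal R^k\lesssim s.\tag{3.2}$$
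The bound $Y_s\lesssim s$ persists when $\xi$ is evaluated at a time within $h$ of $t_n$.

We also need the residual at the new time level,
$$\tilde\rho^n=\delta u+\frac s{\sqrt\pi}\nabla\Psi(g^n,u'),\qquad\tilde{\mathcal R}^n=s^{-1}\|\tilde\rho^n\|_2^2.$$
We have $|\tilde\rho^n-\rho^n|\lesssim s(|\delta u|^{3/4}+h)$. By Hölder's inequality and (2.6), $\sum_n\int|\delta u|^{3/2}\lesssim s^{3/4}h^{-1/4}\le1$. Hence
$$\sum_n\tilde{\mathcal R}^n\lesssim s.\tag{3.3}$$

### Step 2. Improved bounds on the weighted error

Let
$$M=s+\max_{t_n\le T}\|\chi^n-\bar\chi(t_n)\|_1.$$
Splitting $\mathbb T$ at distance $\sqrt s$ from $\Gamma$ and using (3.2), we get $M\lesssim\sqrt s$. We claim that
$$\int\chi^n\cdot\vartheta(t)+\int u^n\cdot\vartheta(t)\lesssim M^{3/2}\qquad\text{for }|t-t_n|\le h.\tag{3.4}$$
Since $h\le M^{3/2}$, it suffices to take $t=t_n$.

Let $R=C_1\sqrt M$. Suppose $\chi^n(x)=e_k$ and $\operatorname{dist}(x,\Omega_k)\ge C_1R$. Then
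$$\gamma_R*\chi_k^n(x)\le M/R^2+e^{-C_1^2/2}<\varepsilon_0$$
for a fixed large $C_1$. By Proposition 2.4(c), such points have total area $O(Rs)$. Thus $\int\chi^n\cdot\vartheta\lesssim RM+Rs\lesssim M^{3/2}$.

Next, $\gamma_s*\vartheta_k\le\vartheta_k+Cs$ everywhere, and $\int_{\Omega_k}\gamma_s*\vartheta_k\lesssim s^2$. Hence $\int u^n\cdot\vartheta\le\int\chi^n\cdot\vartheta+CsM$. This proves (3.4).

Now apply Proposition 2.4(b) with $\Theta=\min\{\vartheta_k^2/\lambda^2,1\}$, where $0<\lambda\lesssim1$. We have $|\nabla\Theta|+\Theta\lesssim\vartheta_k/\lambda^2$ and $U_k\lesssim u_k$. Together with $d_{ij}\lesssim\vartheta_i+\vartheta_j$, this gives
$$\int\min\{\vartheta_k^2/\lambda^2,1\}\,\mu_k+\int\min\{d_{ij}^2/\lambda^2,1\}\,w_1\lesssim\lambda^{-2}M^{3/2}+s.\tag{3.5}$$

### Step 3. Duality

Let $\ell\ge\sqrt s$, and let $\zeta,\theta,f,\lambda$ be as in Lemma 3.4. Define
$$\hat g_k=-\zeta\cdot\xi_k,\qquad\hat\eta_k=(\operatorname{div}\zeta)\xi_k-(\nabla\zeta)\xi_k+\theta\xi_k^\perp,\qquad K_k=\partial_t\hat g_k+\operatorname{div}\hat\eta_k.$$
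We shall prove that
$$\Big|\int(\chi^N-\bar\chi(t_N))\cdot\hat g(t_N)\Big|\lesssim s+M^{3/2}/\ell.\tag{3.6}$$

**Continuous identities.** We have
$$\operatorname{div}\hat\eta_k=\operatorname{div}\zeta\operatorname{div}\xi_k-\operatorname{tr}(\nabla\zeta\nabla\xi_k)+\operatorname{div}(\theta\xi_k^\perp).$$
Hence $|K|\lesssim\lambda^{-2}$ and $|\nabla K|\lesssim\lambda^{-3}$.

On $\Gamma_{ij}$, dropping indices, $\partial_\tau\xi=-V\tau$ and $\partial_n\xi=\beta\tau$ for some scalar $\beta$. It follows that
$$\theta=-n\cdot\partial_\tau\zeta+V\zeta\cdot\tau,\tag{3.7}$$
$$\partial_t(\zeta\cdot\xi)=\partial_t^\circ f-V(n\cdot\partial_n\zeta+\beta\,\zeta\cdot\tau),$$
$$\operatorname{div}\hat\eta_{ij}=-Vn\cdot\partial_n\zeta-\beta\,n\cdot\partial_\tau\zeta+\partial_\tau\theta-\beta\theta.$$
Therefore $K_{ij}=-\partial_t^\circ f-\partial_\tau^2f=0$ on $\Gamma_{ij}$. By Proposition 1.2(c),
$$|K_i-K_j|\lesssim\lambda^{-3}\vartheta_i\quad\text{in }\Omega_j.\tag{3.8}$$

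Also $\hat\eta_{ij}\cdot n=\tau\cdot\partial_\tau\zeta$. Integration by parts along the edges and the junction condition give
$$\sum_k\int\bar\chi_k\operatorname{div}\hat\eta_k=-\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}Vf.$$
Thus
$$\frac d{dt}\int\bar\chi\cdot\hat g=\int\bar\chi\cdot K,\qquad\Big|\frac{d^2}{dt^2}\int\bar\chi\cdot\hat g\Big|\lesssim\lambda^{-4}.\tag{3.9}$$

Finally, for $|p|\le1$ and $\xi=\xi_{ij}$,
$$\begin{aligned}&\operatorname{div}\zeta-p\cdot(\nabla\zeta)p-g_{ij}\zeta\cdot(p-\xi)-\hat\eta_{ij}\cdot p\\&\qquad=(1-\xi\cdot p)\operatorname{div}\zeta-(p-\xi)\cdot\nabla\zeta(p-\xi)-H\cdot(p-\xi),\end{aligned}\tag{3.10}$$
where $H=\nabla\zeta^T\xi+\theta\xi^\perp+g_{ij}\zeta$. By (3.7), $H$ is normal to $\Gamma_{ij}$. So (1.2) bounds the modulus of (3.10) by
$$C\lambda^{-1}\big(1-\xi\cdot p+\min\{d_{ij}^2/\lambda^2,1\}\big).$$

**One time step.** Evaluate all continuous fields at $t_n$, and form $p,v,w_m,\omega$ from $\chi'$. We write $\simeq$ for equality up to an error $O(\mathcal E_n)$, where
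$$\mathcal E_n=h\big(s\lambda^{-1}+M^{3/2}\lambda^{-3}+h\lambda^{-4}\big)+\tilde{\mathcal R}^n.$$
Note that $\|\delta u\|_2\lesssim(s\tilde{\mathcal R}^n)^{1/2}+s^{3/2}$. Lemma 2.3(c), with base point $u'$, and (2.9) give
$$\int\big(\Psi(\hat g,u')-\Psi(\hat g,u)\big)\simeq h\,\delta E(\chi';\zeta)+\int\langle W,\delta u\rangle,$$
where $W=\nabla\Psi(\hat g,u')-\sqrt\pi\,s\,\zeta\cdot\nabla u'$. By Lemmas 2.2 and 2.3(b),
$$W=\tfrac12\psi_2'(v)\,\zeta\cdot(p-\xi_{ij})\,(e_i-e_j)+R,\qquad|R|\big(|R|+\psi_2'(v)\big)\lesssim\omega.$$
Hence $\|W\|_2^2\lesssim sY_s\lesssim s^2$, and so $|\int\langle W,\tilde\rho^n\rangle|\lesssim s^3+\tilde{\mathcal R}^n$.

Insert $\delta u=\tilde\rho^n-\frac s{\sqrt\pi}\nabla\Psi(g,u')$ and use Lemma 2.3(b) again. We find
$$\int\langle W,\delta u\rangle\simeq-h\int\sigma_{ij}w_2\,g_{ij}\,\zeta\cdot(p-\xi_{ij}).$$
For $\delta E(\chi';\zeta)$ use (2.7), and replace $w_1$ by $w_2$ by means of (2.4). The bound on $\operatorname{div}\zeta$ in Lemma 3.4 makes this error $O(hs)$. Then (3.10), (3.5) and (2.3) yield
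$$\begin{aligned}\int\big(\Psi(\hat g,u')-\Psi(\hat g,u)\big)&\simeq h\int\sigma_{ij}w_2\,\hat\eta_{ij}\cdot p\\&\simeq h\sum_k\int\psi_2(u_k')\operatorname{div}\hat\eta_k\simeq h\int\Psi(\operatorname{div}\hat\eta,u').\end{aligned}$$
The last step uses $\Psi_k(u')=\psi_2(u_k')+O(\omega)$ and $\int\omega\lesssim s^2$.

Put
$$S^n=\int\Psi(\hat g(t_n),u^n)-\int\bar\chi(t_n)\cdot\hat g(t_n).$$
Taylor's formula in time and (3.9) give
$$S^{n+1}-S^n\simeq h\int\big(\Psi(K,u')-\bar\chi\cdot K\big)=h\sum_{k,l}\int_{\Omega_l}\Psi_k(u')(K_k-K_l).$$
By (3.8), $\Psi_k(u')\lesssim u_k'$ and (3.4), the right-hand side is $O(\mathcal E_n)$.

Now sum over $n<N$. We have
$$\sum h\lambda^{-1}\lesssim1,\qquad\sum h\lambda^{-3}\lesssim\ell^{-1},\qquad\sum h^2\lambda^{-4}\lesssim h\ell^{-2}\le s.$$
Together with (3.3) and $S^0=O(s)$, this bounds $S^N$. Replacing $\Psi(\hat g,u^N)$ by $\chi^N\cdot\hat g$ costs $O(s)$, and (3.6) follows.

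### Step 4. The $L^1$ error

Fix $N$ and write $\chi=\chi^N$, $\bar\chi=\bar\chi(t_N)$. Let $\ell\ge\sqrt s$ be smaller than a geometric constant, and put
$$\mathcal E=s+\ell\sqrt s+M^{3/2}/\ell.$$

**Along the edges.** For an edge in $\Gamma_{ij}$, consider the strip $\Sigma$ of points $y+zn_{ij}(y)$ with $|z|<c\ell$, where $y$ is at arclength at least $\ell$ from the end points. For small $c$ these strips are disjoint, and $\vartheta_k\gtrsim\ell$ on $\Sigma$ for $k\ne i,j$. Put $U=U_i$. We claim that
$$\int_\Sigma\big(|\partial_yU|+(\partial_zU)^+\big)\lesssim\sqrt s+M^{3/2}/\ell^2.\tag{3.11}$$
There are three cases.

- If the dominant pair is $\{i,j\}$, Lemma 2.2 and (1.1) bound the integrand by $Cw_1(1-\xi_{ij}\cdot p)^{1/2}+C\omega/s$. This contributes $O(\sqrt s)$.
- If it is $\{i,k\}$ with $k\ne j$, the integrand is $O(\mu_k+\omega/s)$, and (3.5) applies with $\lambda=\ell$.
- Otherwise the integrand is $O(\omega/s)$.

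Define
$$w^+(y)=\int_0^{c\ell}U\,dz,\qquad w^-(y)=\int_{-c\ell}^0(1-U)\,dz,\qquad w=w^+-w^-.$$
On each normal segment,
$$\min\{w^+,w^-\}\lesssim\int U(1-U)\,dz+\ell\int(\partial_zU)^+dz.$$
This is trivial if $\int(\partial_zU)^+dz>\frac14$. Otherwise $U\le\frac34$ for all $z>0$, or $U\ge\frac14$ for all $z<0$, according to whether $U(y,0)\le\frac12$. Using (2.1), (3.4) and (3.11), we conclude that
$$\int_\Sigma|\chi-\bar\chi|\lesssim\int|w|\,dy+\mathcal E.$$

Divide the edge into intervals of length comparable to $\ell$, and apply Poincaré's inequality on neighbouring intervals. This gives a function $f^N$ as in Lemma 3.4, a signed sum of disjoint bumps, with
$$\int|w|\,dy\lesssim\int f^Nw\,dy+\ell\int|w'|\,dy.$$
The last term is $O(\mathcal E)$ by (3.11). Extend $f^N$ by zero to the other edges.

Recall that $\hat g_{kl}=-f^N$ on $\Gamma_{kl}$ and $|\nabla\hat g|\lesssim1/\ell$. Thus on $\Sigma$,
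$$(\chi-\bar\chi)\cdot\hat g=-\sigma_{ij}f^N(y)(\chi_i-\bar\chi_i)+O(\chi\cdot\vartheta/\ell).$$
Outside $\Sigma$ the left-hand side is $O(\chi\cdot\vartheta/\ell)$. The Jacobian $1+O(z)$ of the coordinates produces an error of the same kind. By (3.4) and (3.6), $|\int f^Nw\,dy|\lesssim\mathcal E$.

A point outside all strips and outside the discs $D(x_*,2\ell)$ about the junctions $x_*$ is at distance at least $c\ell$ from $\Gamma$. There $|\chi-\bar\chi|\lesssim\chi\cdot\vartheta/\ell$. Altogether,
$$\int_{\mathbb T\setminus\bigcup D(x_*,2\ell)}|\chi-\bar\chi|\lesssim\mathcal E.\tag{3.12}$$

**Near a junction.** Phases other than $1,2,3$ contribute $O(M^{3/2})$ by (3.4). Consider phase $1$. Up to an area $O(\ell^3)$, the set $D(x_*,2\ell)\setminus\Omega_1$ is covered by
$$\Pi_j=\{x\in D(x_*,2\ell):(x-x_*)\cdot n_{1j}(x_*)>C\ell^2\},\qquad j=2,3.$$
Let $a$ be the outgoing unit tangent of $\Gamma_{12}$ at $x_*$. Then $a\cdot n_{12}(x_*)=0$ and $a\cdot n_{13}(x_*)<0$. For large $C$, the translate $\Pi_2+5\ell a$ meets neither $\Omega_1$ nor any of the discs in (3.12).

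On $D(x_*,7\ell)$, Lemma 2.2 gives
$$(a\cdot\nabla U_1)^-\lesssim w_1(1-\xi_{ij}\cdot p)^{1/2}+\ell\mu_1+\omega/s.$$
By Proposition 2.4(b), $\int_{D(x_*,7\ell)}\mu_1\lesssim\ell$. Integration along segments therefore yields
$$\int_{\Pi_2}U_1\le\int_{\Pi_2+5\ell a}U_1+C\ell(\sqrt s+\ell^2)\lesssim\mathcal E+\ell^3.$$
The set $\Pi_3$ and the phases $2,3$ are treated in the same way.

**End of the proof.** Taking the maximum over $N$, we obtain $M\lesssim\mathcal E+\ell^3$. With $\ell=\Lambda\sqrt M$ and $\Lambda\ge1$, this reads
$$M\le C\big(s+\Lambda\sqrt{Ms}+M/\Lambda+\Lambda^3M^{3/2}\big),$$
where $C$ does not depend on $\Lambda$. Fix $\Lambda=4C$. Since $M\lesssim\sqrt s$, this $\ell$ is admissible for small $h$, and the last two terms can be absorbed. Hence $M\lesssim s$. Finally,
$$E_s(\chi^n)-E(\bar\chi(t_n))=A^n+\sum_k\int\big(\chi_k^n-\bar\chi_k(t_n)\big)\operatorname{div}\xi_k=O(s)$$
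by (3.2). ∎

## 4. Conclusion

Multiphase thresholding approximates smooth planar network flows with order $\sqrt h$ in $L^1$ and in energy. The proof needs no regularity of the discrete interfaces and no description of the discrete solution inside a junction. Stability and consistency give a relative energy of order $\sqrt h$. Duality then gives the same order for the phases, because the nonlinear remainders are controlled by the relative energy.

The result concerns the time-discrete scheme before the first topological change. The proof of Proposition 2.4 uses the dimension two in an essential way.

## Appendix A. Proofs of the preliminary results

**Lemma A.1 (Extension).** *Let $\lambda\equiv1$, or let $\lambda$ be as in Lemma 3.4. Derivatives on edges refer to fixed smooth parametrizations.*

*(a) Let $\varphi$ be smooth on each edge and continuous on $\Gamma$, with $\sum^\circ\sigma_{ij}\partial_\tau\varphi=0$ at junctions. Let $\nu\in\{-1,0,1\}$, and assume that $|\partial_t^a\partial_y^k\varphi|\lesssim\lambda^{\nu-k-2a}$ for all $a\ge0$ and $k\ge\nu^+$. If $\nu=1$, assume also that $\varphi$ vanishes at all end points, and at one fixed parameter value on each closed edge. Then $\varphi$ has a $C^{10}$ extension to $\mathbb T$ with $|\partial_t^a\nabla^k\varphi|\lesssim\lambda^{\nu-k-2a}$ for $k\ge\nu^+$, $a+k\le10$.*

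*(b) Let $f_{ij}$ be smooth on each edge, with $\sum^\circ\sigma_{ij}f_{ij}=0$ at junctions and $|\partial_t^a\partial_y^kf|\lesssim\lambda^{-k-2a}$. Then there is $\zeta\in C^9$ with $\zeta\cdot n_{ij}=f_{ij}$, $|\partial_t^a\nabla^k\zeta|\lesssim\lambda^{-k-2a}$ for $a+k\le9$, and $\|\operatorname{div}\zeta(t)\|_{W^{1,\infty}}\lesssim1$.*

*Proof.* (a) At a junction $x_*(t)$, choose a polynomial in $x-x_*$ that agrees with $\varphi$ to order $11$ along the three edges. This is done degree by degree. In degree one the hypothesis is the solvability condition, since $\sum^\circ\sigma_{ij}\tau_{ij}=0$ is the only relation between the tangents. In higher degree, a homogeneous polynomial can be prescribed freely on three distinct lines. The coefficients of degree $k$ have time derivatives $O(\lambda^{\nu-k-2a})$.

Cut this polynomial off at radius $c\lambda$ and subtract it from $\varphi$. Extend the remainder on each edge constantly along normals. Multiply it by a cutoff that equals one on the edge and is supported in a thin tube narrowing to a wedge at the end points.

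Derivatives of order $j$ of this cutoff are $O(r^{-j})$, where $r\le1$ is the truncated distance to the junctions. For $r<\lambda$, the vanishing of the remainder compensates these factors. For $r\ge\lambda$, use $r^{-1}\le\lambda^{-1}$. When $\nu=1$, use in addition that the $a$-th time derivative of the remainder is $O(r\lambda^{-2a})$.

(b) On each edge, subtract from $f$ a multiple of a fixed interior bump so that the integral becomes zero. The multiples are bounded, with $a$-th time derivative $O(\lambda^{-2a})$, and each bump times $n$ has a fixed smooth extension. Extend the primitive $\varphi$ of the difference by (a) with $\nu=1$. Let $\zeta$ be $-(\nabla\varphi)^\perp$ plus the extended bump terms. Only the latter contribute to the divergence. ∎

**Proof of Proposition 1.2.** Apply Lemma A.1(b) to $f=V$ with $\lambda=1$ to obtain $B$. Its flow $\Phi_t$ transports the network. Define
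$$\vartheta_i(t,\Phi_t(y))=\min\{\operatorname{dist}(y,\Omega_i(0)),1\}.$$
Then (c) follows, because the angles at the junctions are positive.

The conditions $\xi_{ij}=n_{ij}$ on $\Gamma_{ij}$ and $|\xi_{ij}|\le1-cd_{ij}^2$ are convex. It therefore suffices to construct $\xi$ locally and to glue with a partition of unity transported by $\Phi_t$. Away from $\Gamma$, take $\xi=0$.

Near an interior point of $\Gamma_{ij}$, project the points $Q_k$ orthogonally onto the line through $Q_i,Q_j$. This gives numbers $\hat Q_k$ with $\hat Q_i-\hat Q_j=\sigma_{ij}$. By affine independence, all other distances strictly decrease. Take $\xi_k=(1-\delta^2)\hat Q_k\nabla\delta$, where $\delta$ is the signed distance to the edge.

Near a junction, project onto the plane through $Q_1,Q_2,Q_3$. Identify this plane with $\mathbb R^2$ so that $\hat Q_i-\hat Q_j=\sigma_{ij}n_{ij}$ at the junction at time zero. Again all distances outside the triple strictly decrease. As in [6], we rotate this configuration rigidly.

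On each of the three edges, $n_{ij}$ is the rotation of $(\hat Q_i-\hat Q_j)/\sigma_{ij}$ by an angle $\alpha$. This angle is continuous at the junction, and $\partial_\tau\alpha=-V$. Extend $\alpha$ locally by Lemma A.1(a), and let $\xi_k^0$ be $\hat Q_k$ rotated by $\alpha$.

Let $\delta_{12}$ be the signed distance to a smooth prolongation of the edge $12$. Put
$$\Xi_k^{12}=-\delta_{12}^2\,\xi_k^0+\mathbf 1_{k=3}\,|x-x_*|^2(\xi_{13}^0+\xi_{23}^0),$$
and define $\Xi^{23},\Xi^{31}$ cyclically. Take an angular partition of unity $\Theta^{12},\Theta^{23},\Theta^{31}$ about $x_*$, transported by $\Phi_t$. Choose $\Theta^{12}$ equal to one in a wedge about the edge $12$, and supported in the two adjacent sectors away from the other edges; likewise for the other two. Set
$$\Xi=\sum\Theta^{ab}\,\Xi^{ab},\qquad\xi=\xi^0+\Xi.$$
Since $1+\xi^0_{13}\cdot\xi^0_{23}>0$, the three pairs of the junction satisfy $\xi_{ij}^0\cdot\Xi_{ij}\le-cd_{ij}^2$ and $|\Xi_{ij}|\lesssim d_{ij}^2$. Both conditions follow near $x_*$.

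The fields $\Xi^{ab}$ vanish to second order at $x_*$. Hence $t\mapsto\xi(t,\Phi_t(\cdot))$ is of class $C^2$ with values in $W^{2,\infty}$. The function $|\xi_{ij}(t,\Phi_t(\cdot))|^2-1$ and its gradient vanish on $\Gamma_{ij}(0)$ for all $t$. The same is then true of its time derivative, which completes (b). ∎

**Proof of Lemma 2.2.** Since $\gamma_r+r|\nabla\gamma_r|\lesssim\gamma_{2r}$, we have $u_k+r|\nabla u_k|\lesssim\omega$ for $k\ne i,j$. This gives all pointwise formulas except the one for $\psi_m(u_j)$.

For that formula, let $f_\varepsilon=(1-\varepsilon)u_j+\varepsilon(1-u_i)$. By (2.2) and the bounds on $\psi_m'$ and $I\psi_m''$, the derivative of $\psi_m'(f_\varepsilon)\nabla f_\varepsilon$ in $\varepsilon$ is $O(\omega/r)$. At $\varepsilon=1$ this vector equals $w_mp$.

Integration by parts gives (2.3). The first bound in (2.4) follows from (2.3) with $H_k=\xi_k$, from (2.1), and from $E_r=\int\sigma_{ij}w_1+O(Z_r)$. For the second, write $1=(1-\xi_{ij}\cdot p)+\xi_{ij}\cdot p$ and apply (2.3) with $H_k=a\xi_k$ for $m=1$ and $m=2$. ∎

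**Proof of Lemma 2.3.** Define the affine functions
$$\pi_{ij}(u)=\frac{\langle u-e_j,e_i-e_j\rangle}{2\sigma_{ij}}=1-\pi_{ji}(u).$$
By the strict triangle inequality, $c(1-u_j)\le\pi_{ij}\le1-u_j$. Also $|\pi_{ij}-u_i|\le1-u_i-u_j$.

Let $\phi\ge0$ be smooth and vanish exactly on $(-\infty,P^{-2}]$. Away from the vertices, put
$$\kappa_{ij}=\frac{\phi(u_iu_j/q)}{\sum_{a<b}\phi(u_au_b/q)},\qquad\Psi_i=\sum_{j\ne i}\kappa_{ij}\,\psi_2(\pi_{ij}),$$
and extend $\Psi_i$ by continuity. On the support of $\kappa_{ij}$ we have $u_i\ge(1-u_j)/P^2$, so $\Psi_i\lesssim u_i$.

The function $q$ is comparable to the distance to the vertices, and the $k$-th derivatives of $\kappa_{ij}$ are $O(q^{-k})$. Near $e_i$, only pairs containing $i$ contribute, and
$$\Psi-g_i=\sum_j\kappa_{ij}(g_j-g_i)\psi_2(\pi_{ji}),\qquad\pi_{ji}\approx q.$$
Therefore $|\nabla\Psi|\lesssim q^{3/4}$ and $|\nabla^2\Psi|\lesssim q^{-1/4}$. This gives (a) and the $C^{1,3/4}$ regularity.

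If $1-u_i-u_j<q/P^2$, then $\kappa_{ij}=1$ near $u$, and $\nabla\Psi=\frac12g_{ij}\psi_2'(\pi_{ij})(e_i-e_j)$. In this case (b) follows because $(\psi_2')^2$ is Lipschitz. Otherwise $|R|+\psi_2'(u_i)\lesssim q^{3/4}$ and $q\lesssim1-u_i-u_j$, which again gives (b).

The Taylor remainder is bounded by $C\min\{|u'-u|^{7/4},|u'-u|^2q(u)^{-1/4}\}$. Use the first bound if $\rho\ge sq^{3/4}$ and the second otherwise. This gives (c). ∎

## Appendix B. Coercivity of the relative energy

We prove Proposition 2.4. Partitions are extended periodically to $\mathbb R^2$. Put
$$\mathcal S_r(\varepsilon)=\{\chi\cdot(\gamma_r*\chi)<\varepsilon\}.$$

**Three-phase points and the defect $\Delta_r$.** The substitution $z\to2z$ in $E_{2r}$ gives
$$\Delta_r=\frac{c_0}{2r}\iint\gamma_{\sqrt2r}(z)\big(\sigma_\chi(x-z,x)+\sigma_\chi(x,x+z)-\sigma_\chi(x-z,x+z)\big)\,dz\,dx.$$
The bracket is nonnegative. It is at least $c$ when $\chi(x)$ differs from both $\chi(x\pm z)$. For $x\in\mathcal S_r(2/5)$, this happens on a set of $\gamma_r$-measure at least $1/5$. Since $\gamma_r\le2\gamma_{\sqrt2r}$,
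$$|\mathcal S_r(2/5)|\lesssim r\Delta_r.\tag{B.1}$$
By (2.2), each $u_k$ has Lipschitz constant at most $0.4/r$, and $0.4-0.4/8>1/3$. Hence:

(B.2) *A disc of radius $r/8$ cannot contain three points of different phases that all lie outside $\mathcal S_r(2/5)$.*

Fix $\varepsilon\in(0,2/5]$. A point outside $\mathcal S_r(\varepsilon)$ has area at least $c_\varepsilon r^2$ of its own phase within distance $C_\varepsilon r$. Let $\mathcal F_{r,k}$ be the set of $x$ for which three phases each occupy area at least $c_\varepsilon r^2$ in $D(x,2^kr)$.

Given $x$, order the phases by the distance from $x$ to their points outside $\mathcal S_r(\varepsilon)$. Let $\beta r$ be the third of these distances. Discarding the first two phases gives
$$\omega(x)\le\gamma_{2r}*\mathbf 1_{\mathcal S_r(\varepsilon)}(x)+e^{-\beta^2/8}.$$
If $\beta<\infty$, then $x\in\mathcal F_{r,k}$ for the least $k$ with $2^k\ge\beta+1+C_\varepsilon$. Thus, with constants depending on $\varepsilon$,
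$$rZ_r\lesssim|\mathcal S_r(\varepsilon)|+\sum_{k\ge0}e^{-c4^k}|\mathcal F_{r,k}|.\tag{B.3}$$

If $x\in\mathcal F_{r,k}$, then by (B.2) one of the three phases lies, within $D(x,2^kr)$, entirely in $\mathcal S_{2^{k+3}r}(2/5)$. Fubini's theorem and (B.1) give $|\mathcal F_{r,k}|\lesssim8^kr\Delta_{2^{k+3}r}$. With $\varepsilon=2/5$ we conclude that
$$Z_r\lesssim\sum_{k\ge0}4^{-k}\Delta_{2^kr}.\tag{B.4}$$

**Local monotonicity.** Fix a small $\varepsilon_1>0$. By Proposition 1.2 there is $r_0>0$ with the following property. In each disc $D$ of radius $10r_0$ we can declare *active* either no pair, or one pair, or the three pairs of a junction, so that:

- each inactive pair satisfies $|\xi_{ij}|\le1-c$ on $D$;
- each active pair satisfies $|\xi_{ij}-\nu_{ij}|\le\varepsilon_1$ on $D$, for constant unit vectors $\nu_{ij}=-\nu_{ji}$.

In the third case the $\nu_{ij}$ are the normals at the junction.

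For an active pair $i<j$, set $\mu_{ij}=-\mu_{ji}=w_1p$ at points where this pair is dominant and $|p-\nu_{ij}|\le2\varepsilon_1$. In all other cases set $\mu_{ij}=0$. Let $\mathfrak e=w_1(1-\xi_{ij}\cdot p)+\omega/r$, so that $\int\mathfrak e\lesssim Y_r$. Lemma 2.2 and (1.1) give, on $D$,
$$\nabla U_k=-\sum_j\mu_{kj}+O(\mathfrak e),\qquad\mu_k\lesssim\sum_j|\mu_{kj}|+\mathfrak e.\tag{B.5}$$
For each $k$, the active $\nu_{kj}$ are linearly independent. So, for small $\varepsilon_1$, there is an arc $\mathcal C_k$ of unit vectors, of length at least $c$, such that
$$a\cdot\nabla U_k\ge c\mu_k-C\mathfrak e\quad\text{on }D,\qquad a\in\mathcal C_k.\tag{B.6}$$
Multiply (B.6) by $\Theta$ and by a partition of unity, and integrate by parts. This proves (b).

Next let $2r\le R\le r_0$, and let $x\in\mathcal S_R(\varepsilon_0)\setminus\mathcal S_r(2/5)$ belong to phase $k$. Then $U_k(x)\ge\psi_1(2/5)$. On the other hand, the mean of $U_k(x+z)$ over the sector $|z|<R$, $z/|z|\in\mathcal C_k$, is $O(\varepsilon_0)$. This follows from $U_k\lesssim u_k$ and $R^{-2}\gamma_r*\mathbf 1_{D(0,R)}\lesssim\gamma_R$.

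For a fixed small $\varepsilon_0$, the mean of $(U_k(x)-U_k(x+z))^+$ over the sector is therefore at least $c$. Integrating in $x$ and using (B.6) and (B.1), we get
$$|\mathcal S_R(\varepsilon_0)|\lesssim r\Delta_r+R\int\mathfrak e\lesssim RY_r.\tag{B.7}$$
This proves (c).

**Counting junctions.** We claim that, with a constant independent of $R/r$,
$$Z_R\lesssim R+Y_r\qquad\text{for }R\ge2r.\tag{B.8}$$
This is trivial for $R>r_0$. Otherwise apply (B.3) at scale $R$ with $\varepsilon=\varepsilon_0$. Put $L=2^kR$ and $\delta=(R/L)^4$. In view of (B.7), it suffices to prove
$$|\mathcal F_{R,k}|\lesssim\delta^{-2}L(L+Y_r).\tag{B.9}$$
Again we may assume $L\le r_0$. The functions $U_l,\mu_l,\mu_{lj},\mathfrak e$ below are formed at scale $r$. A tilde denotes convolution with a mollifier at scale $L$ that is supported in $D(0,3L)$ and bounded below by $cL^{-2}$ on $D(0,2L)$.

Let $x\in\mathcal F_{R,k}$. Since $\psi_1(v)\gtrsim v^2$, there are three phases $l$ for which the means of $U_l$ and $1-U_l$ over $D(x,2L)$ are at least $c\delta$. We have $|\nabla U_l|+U_l(1-U_l)/r\lesssim\mu_l$. Poincaré's inequality then gives $\tilde\mu_l(x)\gtrsim\delta/L$ for these three phases. By (B.5), one of two alternatives holds:

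- $\tilde{\mathfrak e}(x)\gtrsim\delta/L$;
- the disc has three active pairs, and two of $|\tilde\mu_{12}|,|\tilde\mu_{23}|,|\tilde\mu_{31}|$ are at least $c\delta/L$.

In a disc with three active pairs, let $J=\pm\nabla\tilde U_1\wedge\nabla\tilde U_2$, with the sign of $\nu_{12}\wedge\nu_{23}$. Then $|J|\lesssim L^{-2}$. Where $\tilde{\mathfrak e}\le1/L$, (B.5) gives
$$J=\pm\big(\tilde\mu_{12}\wedge\tilde\mu_{23}+\tilde\mu_{23}\wedge\tilde\mu_{31}+\tilde\mu_{31}\wedge\tilde\mu_{12}\big)+O(\tilde{\mathfrak e}/L).$$
Since $\sum^\circ\sigma_{ij}\nu_{ij}=0$, each signed wedge product is at least $c$ times the product of the two lengths. Set $J=0$ in the other discs. In all cases we obtain, on the concentric disc of radius $2r_0$,
$$\delta^2L^{-2}\,\mathbf 1_{\mathcal F_{R,k}}\lesssim J+C\tilde{\mathfrak e}/L.$$
For a fixed cutoff $\phi$, integration by parts gives
$$\Big|\int\phi J\Big|\le\int|\nabla\phi|\,|\nabla\tilde U_2|\lesssim1.$$
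Summing over a finite cover proves (B.9).

**Comparison of scales.** Use the subscript $k$ for the scale $r_k=2^ks$. Then $A_k-A_{k+1}=\Delta_k\ge0$. By (2.4), (B.4) and (B.8),
$$Y_j\le A_0^++Cr_j+C\sum_{i\ge0}4^{-i}\Delta_{j+i},\qquad-A_k\le C(r_k+Y_j)\quad(k>j).\tag{B.10}$$
Let $Y_*=\min_{0\le j<n}Y_j$, with $n$ to be chosen. The second inequality gives
$$\sum_{j<n}\Delta_{j+i}=A_i-A_{i+n}\le A_0^++C(r_{i+n}+Y_*).$$
Summing the first inequality over $j<n$, we obtain
$$nY_*\le(n+C)A_0^++Cr_n+CY_*,$$
with $C$ independent of $n$. Fix $n\ge2C$. Then $Y_*\lesssim A_0^++s$.

Since $A_k$ is nonincreasing, (B.10) now gives $-A_k\lesssim A_0^++2^ks$ for every $k\ge0$. For $k=0$ this shows $A_0\ge-Cs$. It also gives $\Delta_i\lesssim A_0^++2^is$, and hence $Y_0\lesssim A_0^++s$ by (B.10). This proves (a). ∎

## Appendix C. The dual problem

We prove Lemma 3.4. Solve backward in time
$$\partial_t^\circ f+\partial_\tau^2f=0,\qquad f(t_N)=f^N,$$
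with the junction conditions
$${\sum}^\circ\sigma_{ij}f_{ij}=0,\qquad\partial_\tau f_{12}=\partial_\tau f_{23}=\partial_\tau f_{31}.$$
In fixed parametrizations, this is a linear parabolic system with smooth coefficients. It satisfies the complementing condition. Indeed, for decaying solutions $c_{ij}e^{-\beta y}$ of the model problem, the derivative conditions make the three $c_{ij}$ equal, and the sum condition makes them zero.

We use two facts from Solonnikov's theory of such systems [18].

- Smooth data that are compatible to all orders give a unique smooth solution. Our data are compatible because they vanish near the junctions.
- On a parabolic cylinder of unit size, which may meet the boundary, each $C^k$ norm of a solution is bounded by its $L^2$ norm on a larger cylinder. If that cylinder reaches the time of the data, finitely many derivatives of the data are added to the bound.

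Fix $(t_0,x_0)$, and put $\lambda_0=\lambda(t_0)$ and $\phi=\exp(-\operatorname{dist}(\cdot,x_0)/\lambda_0)$. Differentiate
$$\mathcal Q(t)=\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}f^2\phi.$$
The boundary terms from integration by parts are multiples of $\sum^\circ\sigma_{ij}f_{ij}\partial_\tau f_{ij}=0$. The terms caused by the motion of the junctions are absorbed by the trace inequality. Hence $-\mathcal Q'\lesssim\lambda_0^{-2}\mathcal Q$. Since $\mathcal Q(t_N)\lesssim\lambda_0$ and $t_N-t_0\le\lambda_0^2$, we get $\mathcal Q\lesssim\lambda_0$ on $[t_0,t_N]$.

Rescale a cylinder of radius $c\lambda_0$ at $(t_0,x_0)$ to unit size. If it reaches $t_N$, then $\lambda_0\approx\ell$, and the rescaled data have bounded derivatives. The local estimate therefore gives
$$|\partial_t^a\partial_y^kf|\lesssim\lambda^{-k-2a}\qquad\text{for all }a,k.$$
Lemma A.1(b) now provides $\zeta$.

The function $\theta=-\partial_\tau f$ is continuous on $\Gamma$. Differentiate $\sum^\circ\sigma_{ij}f_{ij}=0$ along the path of a junction. The tangential contributions cancel, because $\partial_\tau f$ is the same on the three edges and $\sum^\circ\sigma_{ij}\tau_{ij}=0$. Hence
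$${\sum}^\circ\sigma_{ij}\partial_\tau\theta={\sum}^\circ\sigma_{ij}\partial_t^\circ f_{ij}=0.$$
Lemma A.1(a) with $\nu=-1$ extends $\theta$ with the stated bounds. ∎
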